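\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Arn}{\operatorname{Arn}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{The Least Number of Fixed Points of a\\ Hamiltonian Diffeomorphism on a Coadjoint Orbit}
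\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the least number of fixed points of a smooth Hamiltonian diffeomorphism on every coadjoint orbit of a compact Lie group. On a monotone orbit it is the minimal Chern number. On a general orbit it is the value of an explicit covering problem on the Bruhat graph. In particular, two fixed points suffice on every complete flag manifold, and projective spaces are the only orbits that satisfy the degenerate Arnold conjecture. For the upper bound we average the K\"ahler form along a long gradient flow, use this to prescribe the actions of the fixed points, and then merge fixed points along invariant arcs. The lower bound comes from positivity in quantum Schubert calculus. The merging also works in dimension four, where it produces Hamiltonian diffeomorphisms with a single fixed point.
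\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. A smooth Hamiltonian $H$ generates a flow $\varphi_H^t$ through $\iota_{X_{H_t}}\omega=\dd H_t$. If the fixed points of $\varphi_H^1$ are nondegenerate, their number is at least the sum of the rational Betti numbers of $M$ \cite{Floer,HS,FO,LT}. We are concerned with what happens without nondegeneracy, that is, with the \emph{Arnold number}
\[
\Arn(M,\omega)=\min_{\varphi\in\Ham(M,\omega)}\#\Fix(\varphi).
\]
Let $\crit(M)\geq n+1$ be the least number of critical points of a smooth function on $M$. The degenerate form of Arnold's conjecture \cite{Arnold} reads as follows.

\begin{conjecture}\label{conj}
$\Arn(M,\omega)\geq\crit(M)$.
\end{conjecture}

This holds for standard tori \cite{CZ}, for $\CP^n$ \cite{Fortune}, and for symplectically aspherical manifolds \cite{RO}. When holomorphic spheres are present, the known estimates are usually weaker. Put
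\[
\Gamma=\{(\omega(A),c_1(A)):A\in\pi_2(M)\}\subset\R\times\Z,
\qquad
\Gamma_0=\{t:(t,0)\in\Gamma\},
\]
and let $N$ be the minimal Chern number. On monotone toric and flag manifolds, the methods of Floer, Givental and Schwarz \cite{Floer,Givental,Schwarz} give $\Arn\geq N$.

Buhovsky, Humili\`ere and Seyfaddini \cite{BHS} disproved the analogue of the conjecture for homeomorphisms. Smooth counterexamples are recent. Jiao \cite{Jiao} found two fixed points on $S^2\times S^2$, for all areas of the factors, and \cite{OAI} found three on the quadric threefold. Blakey and Krutowski \cite{BK} determined the Arnold number of the quadrics $Q^n$ with $n\neq4$. They also gave upper bounds for Lagrangian and odd orthogonal Grassmannians, in general far above $N$. For example, they obtain
\[
m+1\leq\Arn(LG(m,2m))\leq\lfloor(m+1)^2/4\rfloor+1 .
\]
Jiao and Yuan \cite{JY} showed that the Arnold number is one or two if $n\geq3$ and $\Gamma_0$ has a sufficiently small positive element. Their hypothesis never holds on a monotone manifold.

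The manifolds in \cite{Jiao,OAI,BK} are coadjoint orbits. By an \emph{orbit} we mean a coadjoint orbit of positive dimension of a compact connected semisimple Lie group $G$, with its Kirillov--Kostant--Souriau form. Products of orbits are orbits. We determine the Arnold number of all of them.

\begin{theorem}\label{thm:monotone}
Every monotone orbit satisfies $\Arn(M,\omega)=N$.
\end{theorem}

Thus the Arnold number is $m$ for $Gr(k,m)$ and $m+1$ for $LG(m,2m)$, and every lower bound in the main theorem of \cite{BK} is attained. For the monotone orbit $E_8/T$ it is $2$, while the conjecture predicts $121$.

For the general answer, fix a maximal torus $T\subset G$ and a circle in $T$ with the same finite fixed set $V\subset M$. Let $2\ell(v)$ be the Morse index at $v\in V$ of the moment map of this circle. The $T$-invariant holomorphic spheres are the \emph{edges} of the Bruhat graph on $V$. Concretely, $V$ is a Weyl group orbit, and an edge joins $v$ to a reflection $s_\alpha v$ and has area proportional to $|\langle v,\alpha^\vee\rangle|$. Call a function $c:V\to\R$ \emph{admissible} if
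\begin{equation}\label{eq:adm}
0<c(w)-c(v)<\omega(e)
\quad\text{for every edge $e$ joining $v,w$ with $\ell(v)<\ell(w)$.}
\end{equation}
A \emph{window} is a subset of $\R\times\Z$ of the form
\[
\{t\}\times\{j+1,\dots,j+n-1\}+\Gamma,\qquad t\in\R,\ j\in\Z .
\]
Let $\kappa(M,\omega)$ be the least number of windows that cover $\{(c(v),\ell(v)):v\in V\}$ for some admissible $c$.

\begin{theorem}\label{thm:general}
Every orbit with $n\geq2$ satisfies $\Arn(M,\omega)=\kappa(M,\omega)$.
\end{theorem}

\begin{corollary}\label{cor}
Every regular orbit $G/T$, in particular every product of two-spheres of arbitrary areas, has a Hamiltonian diffeomorphism with at most two fixed points. An orbit satisfies Conjecture~\ref{conj} if and only if it is a projective space.
\end{corollary}

The method also reaches the value one in dimension four, which is not covered by \cite{JY}.

\begin{theorem}\label{thm:four}
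The blow-up of $\CP^2$ at $k$ general points, $1\leq k\leq6$, with a monotone K\"ahler form, has a Hamiltonian diffeomorphism with exactly one fixed point. So does every closed symplectic four-manifold with $N=1$ and $\Gamma_0$ dense.
\end{theorem}

We do not know whether $\Arn=N$ for every simply connected monotone manifold.

The proof of Theorem~\ref{thm:general} has three steps.

$\bullet$ We first realize every admissible $c$ as the list of critical values of a Morse function without fast periodic orbits (Sections~\ref{sec:start} and~\ref{sec:limit}). This is the main new ingredient. The required values are comparable to the areas of spheres, so a small perturbation cannot produce them. We average $\omega$ along a long stretch of gradient flow. A point of $M$ then behaves like a broken gradient line whose pieces can be rotated independently. This picture is suggested by the degeneration of a flag manifold into toric varieties indexed by Bruhat chains \cite{Chirivi}, which we do not use.

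$\bullet$ Next we merge all fixed points that lie in one window (Section~\ref{sec:merge}). For $n\geq3$, and with an index range shorter by one, this is due to Jiao and Yuan \cite[Proposition 2.8]{JY}. A related strategy of Abouzaid and Shelukhin is reported in \cite{BK}. We give a proof that includes $n=2$. It uses invariant arcs as in \cite{BHS}, and it ends with Takens' collapse \cite{Takens} as in \cite{Jiao}.

$\bullet$ Finally we extract an admissible function from an arbitrary Hamiltonian diffeomorphism with finitely many fixed points (Section~\ref{sec:lower}). We do this by maximizing spectral invariants over nonnegative combinations of Schubert classes.

\section{The averaged form and the starting Hamiltonian}\label{sec:start}

Call a Morse function $H$ \emph{slow} if, for every $t\in(0,1]$, all fixed points of $\varphi_H^t$ are nondegenerate and are critical points of $H$. Small multiples of a Morse function are slow, by Yorke's bound on periods \cite{Yorke}.

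In this section and the next, $(M,\omega,J)$ is any closed K\"ahler manifold with a holomorphic Hamiltonian action $r_\theta$ of $\R/\Z$ whose fixed set $V$ is finite. Let $\mu$ be the moment map, $Z=X_\mu$, and $\psi^s$ the flow of $\nabla\mu=JZ$. This flow is holomorphic and commutes with $r_\theta$. We assume that it is Morse--Smale.

Rotating a nonconstant gradient line from $v$ to $w$ gives a \emph{gradient sphere}. If the points of the line have stabilizer of order $m$, the sphere has area $(\mu(w)-\mu(v))/m$.

\begin{proposition}\label{prop:realize}
Suppose that $c:V\to\R$ satisfies $0<c(w)-c(v)<\omega(\Sigma)$ for every gradient sphere $\Sigma$ from $v$ to $w$. Then $(M,\omega)$ has a slow Morse function with one critical point for each $v\in V$ and no others. That point has value $c(v)$, and its index is the index of $\mu$ at $v$.
\end{proposition}

Let $R$ be a large integer and $L=4^R$. The letter $C$ denotes constants independent of $R$ and of the point of $M$ under consideration. The form
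\[
\Omega=\frac1L\int_0^L(\psi^s)^*\omega\,\dd s
\]
is K\"ahler and cohomologous to $\omega$. By Moser's theorem it suffices to construct the function on $(M,\Omega)$. All norms and distances refer to the original metric.

For $x\in M$ and $Y\in T_xM$ write $x_s=\psi^s(x)$ and $Y_s=\dd\psi^s(Y)$. Then
\begin{equation}\label{eq:basic}
\frac{\dd}{\dd s}\mu(x_s)=|Z(x_s)|^2,\qquad
\int_\R|Z(x_s)|^2\,\dd s\leq C,\qquad
|Y_s|\leq C|Y_{s'}|\ \text{ if }|s-s'|\leq1 .
\end{equation}
The fields $(Y_s)$ form a complex subspace $\mathcal J_x$ of the space of $L^2$ vector fields along the segment $(x_s)_{0\leq s\leq L}$, and $Z\in\mathcal J_x$. Let $\Pi$ be the orthogonal projection onto $\mathcal J_x$, and write $\|\cdot\|$ for the $L^2$ norm.

Suppose that a function $H$ and a field $E$ along the segment satisfy
\begin{equation}\label{eq:dH}
\dd H_x(Y)=\frac1L\int_0^L\omega(E_s,Y_s)\,\dd s\qquad\text{for all }Y\in T_xM .
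\end{equation}
If $X$ is the $\Omega$-Hamiltonian vector of $H$ at $x$, then $\int_0^L\omega(X_s-E_s,Y_s)\,\dd s=0$ for all $Y$. Since $\mathcal J_x$ is complex, this says that $(X_s)=\Pi E$.

The next lemma allows the speed of rotation to jump wherever $Z$ is small.

\begin{lemma}\label{lem:jump}
For $s_0\in[0,L]$, the field $E=\mathbf 1_{[s_0,L]}Z$ satisfies $\|E-\Pi E\|\leq C|Z(x_{s_0})|$.
\end{lemma}

\begin{proof}
Let $P=\nabla_s+\nabla^2\mu$, acting on fields along a gradient line. Since $\nabla_sY_s=(\nabla^2\mu)Y_s$, we have
\begin{equation}\label{eq:adj}
\frac{\dd}{\dd s}\langle\zeta,Y_s\rangle=\langle P\zeta,Y_s\rangle .
\end{equation}
Hence a bounded solution of $P\zeta=0$ along a complete gradient line, constant or not, is orthogonal to every $Y_s$ that decays at $+\infty$ or at $-\infty$. These vectors span the tangent space by the Morse--Smale condition, so $\zeta=0$.

It follows that $\sup|\zeta|\leq C\|P\zeta\|$ for all compactly supported $W^{1,2}$ fields along complete gradient lines. Otherwise, after translating, we find lines and fields with $\sup|\zeta_i|=|\zeta_i(0)|=1$ and $\|P\zeta_i\|\to0$. A subsequence converges locally uniformly to a nonzero bounded solution, which is impossible.

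Now put $W=E-\Pi E$ and solve $P\zeta=W$ on $[0,L]$ with $\zeta(0)=0$. As $W\perp\mathcal J_x$, equation \eqref{eq:adj} gives $\zeta(L)=0$. So $\zeta$ extends by zero, and $\sup|\zeta|\leq C\|W\|$. By \eqref{eq:adj} again,
\[
\|W\|^2=\int_{s_0}^L\langle P\zeta,Z\rangle\,\dd s
=-\langle\zeta(s_0),Z(x_{s_0})\rangle\leq C\|W\|\,|Z(x_{s_0})| .\qedhere
\]
\end{proof}

We now define the Hamiltonian. Fix $\eps>0$ with $\eps m<1$ for the order $m$ of every finite stabilizer. A \emph{chain} is a nonempty set $S\subset V$ lying on one broken gradient line. Both $\mu$ and $c$ increase strictly along a chain.

For a chain $S$, let $g_S:\R\to\R$ be the continuous function that takes the value $c(v)$ at $\mu(v)$ for $v\in S$, is affine between consecutive such points, and has slope $\eps$ on the two outer rays. All its slopes are positive. Choose a smooth $\tilde g_S$ with $|\tilde g_S'|\leq C$ that agrees with $g_S$ on $\mu(S)$ and outside the $1/R$-neighborhood of $\mu(S)$. If $S$ is one point, take $\tilde g_S=g_S$. Put
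\[
H_S(x)=\frac1L\int_0^L\tilde g_S(\mu(x_s))\,\dd s .
\]

Choose smooth functions $\beta_v:M\to[0,1]$ with small disjoint supports, each equal to one near $v$. The time spent near $v$ is measured by
\[
\tau_v(x)=\int_0^L\beta_v(x_s)\,\dd s .
\]
On the support of $\beta_v$ we have
\begin{equation}\label{eq:near}
\dist(\cdot,v)^2+|\mu-\mu(v)|\leq C|Z|^2 .
\end{equation}
Where no $\beta_v$ equals one, $|Z|$ is bounded below, so a gradient line spends time at most $C$ there. Thus $\sum_v\tau_v\geq L-C$. Moreover, if $\tau_v(x)\geq R$, then \eqref{eq:basic} and \eqref{eq:near} give a time $s_v\in[0,L]$ with
\begin{equation}\label{eq:sv}
|Z(x_{s_v})|^2+\dist(x_{s_v},v)^2+|\mu(x_{s_v})-\mu(v)|\leq C/R .
\end{equation}
By compactness of the space of broken gradient lines, the set $\{v:\tau_v(x)\geq R\}$ is therefore a chain for large $R$. Also some $\tau_v(x)$ exceeds $2^{R+1}R$.

Let $\chi:\R\to[0,1]$ be smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. For $S\subset V$ set
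\[
p_S=\frac1R\sum_{k=1}^R\ \prod_{v\in S}\chi\Big(\frac{\tau_v}{2^kR}\Big)
\prod_{v\notin S}\Big(1-\chi\Big(\frac{\tau_v}{2^kR}\Big)\Big).
\]
These functions sum to one, and $p_S\equiv0$ unless $S$ is a chain. Our Hamiltonian is
\[
H=\sum_{S\text{ a chain}}p_SH_S .
\]

\begin{lemma}\label{lem:speed}
Let $X$ be the $\Omega$-Hamiltonian vector of $H$ at $x$. For each $s\in[0,L]$ there is a number $a(s)$ with
\[
|X_s-a(s)Z(x_s)|\leq CR^{-1/2}.
\]
If $\dist(\mu(x_s),\mu(V))>C/R$, then $a(s)=\sum_Sp_S(x)\,g_S'(\mu(x_s))$.
\end{lemma}

\begin{proof}
Equation \eqref{eq:dH} holds with
\[
E_s=\sum_Sp_S\,\tilde g_S'(\mu(x_s))\,Z+\sum_{u\in V}b_uX_{\beta_u},
\qquad
b_u=L\sum_SH_S\frac{\partial p_S}{\partial\tau_u},
\]
where $X_{\beta_u}$ is taken with respect to $\omega$.

We claim that $|b_u|\leq C/R$. At most one of the scales $\theta=2^kR$ has $\chi'(\tau_u/\theta)\neq0$. Pairing $S$ with $S\cup\{u\}$, we see that $|b_u|$ is at most $C/(R\theta)$ times a weighted average of the numbers $L|H_{S\cup\{u\}}-H_S|$. In the terms of nonzero weight, $S$ and $S\cup\{u\}$ are chains and $\tau_v\leq2\theta$ for all $v\notin S$. The segment therefore spends time at most $C\theta$ outside the sets $\{\beta_v=1\}$ with $v\in S$. On those sets, \eqref{eq:near} gives
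\[
|(\tilde g_{S\cup\{u\}}-\tilde g_S)\circ\mu|\leq C|\mu-\mu(v)|\leq C|Z|^2 .
\]
So $L|H_{S\cup\{u\}}-H_S|\leq C\theta$, which proves the claim. Since $|X_{\beta_u}|\leq C|Z|$, the second sum in $E$ has norm at most $C/R$.

Let $j_{S,v}$ be the jump of $g_S'$ at $\mu(v)$. With the times from \eqref{eq:sv}, define
\[
a=\eps+\sum_Sp_S(x)\sum_{v\in S}j_{S,v}\mathbf 1_{[s_v,L]} .
\]
Because $\mu(x_s)$ is monotone in $s$, we have $a(s)=\sum p_Sg_S'(\mu(x_s))=\sum p_S\tilde g_S'(\mu(x_s))$ whenever $\dist(\mu(x_s),\mu(V))>C/R$. The integral of $|Z|^2$ over the remaining times is at most $C/R$, by \eqref{eq:basic}. Hence $\|E-aZ\|\leq CR^{-1/2}$. Lemma~\ref{lem:jump} and \eqref{eq:sv} give $\|aZ-\Pi(aZ)\|\leq CR^{-1/2}$. Therefore
\[
\|X-aZ\|=\|\Pi E-aZ\|\leq CR^{-1/2}.
\]

Finally, fix $s$ and a unit interval $I\subset[0,L]$ containing it. Either $a$ is constant on $I$, or $I$ contains some $s_v$ and $|Z|\leq CR^{-1/2}$ on $I$. In both cases the field $X-a(s)Z$, which lies in $\mathcal J_x$, has $L^2(I)$ norm at most $CR^{-1/2}$. The last estimate in \eqref{eq:basic} turns this into the pointwise bound.
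\end{proof}

\section{Broken gradient lines and the limit behavior}\label{sec:limit}

We now let $R\to\infty$ and show that $H$ is eventually slow.

\begin{proof}[Proof of Proposition~\ref{prop:realize}]
Let $U_v$ be the open set of those $x$ whose whole segment $(x_s)_{0\leq s\leq L}$ lies in the interior of $\{\beta_v=1\}$. On $U_v$ we have
\[
H=c(v)+\eps\Big(\frac1L\int_0^L\mu\circ\psi^s\,\dd s-\mu(v)\Big),
\]
and the Hamiltonian vector field is $\eps Z$. So $v$ is a critical point with the required value and index. By the choice of $\eps$, it is a nondegenerate fixed point at all times in $(0,1]$.

It remains to exclude other fixed points at these times. Suppose that for arbitrarily large $R$ there is a trajectory $x(t)$ outside $V$, possibly constant, with $x(t_0)=x(0)$ and $0<t_0\leq1$. Replacing $t_0$ by a multiple, assume $t_0\geq1/2$. Put $x_s(t)=\psi^s(x(t))$. Its $t$-derivative is the vector $X_s$ of Lemma~\ref{lem:speed}. The functions $\mu$ and $\dist(\cdot,v)$ are invariant under the circle action, so they vary by at most $CR^{-1/2}$ along each curve $t\mapsto x_s(t)$.

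Pass to a subsequence along which $t_0$ converges to $t_*\in[1/2,1]$ and the segments $(x_s(0))_{0\leq s\leq L}$ converge to a broken gradient segment $\Lambda$. Let $v_0,\dots,v_k$ be the critical points on $\Lambda$, in order. There is at least one, since $L\to\infty$. Besides complete lines joining them, $\Lambda$ might contain a half-line before $v_0$ or after $v_k$. By \eqref{eq:sv} and the preceding paragraph, for large $R$ the inequality $p_S(x(t))>0$ implies $S\subset\{v_0,\dots,v_k\}$. We may assume that the time averages of $p_S(x(t))$ converge to numbers $\bar p_S$. Put $g=\sum\bar p_Sg_S$.

Let $y\in\Lambda$ lie on a regular level of $\mu$, and choose $s=s(R)$ with $x_s(0)\to y$. The maps $r_\theta$ are isometries, so Lemma~\ref{lem:speed} gives
\[
\dist\big(x_s(t_0),r_\theta(x_s(0))\big)\leq CR^{-1/2},
\qquad
\theta=\int_0^{t_0}\sum_Sp_S(x(t))\,g_S'(\mu(y))\,\dd t .
\]
Since $x_s(t_0)=x_s(0)$, in the limit we obtain
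\begin{equation}\label{eq:rot}
r_{t_*g'(\mu(y))}(y)=y .
\end{equation}
On a half-line of $\Lambda$ we have $g'=\eps$, and \eqref{eq:rot} contradicts the choice of $\eps$. So there is no half-line.

Suppose $k\geq1$. Let $\Sigma_i$ be the gradient sphere of the piece from $v_{i-1}$ to $v_i$, and $m_i$ the order of its stabilizer. The slope of $g$ on $[\mu(v_{i-1}),\mu(v_i)]$ is a positive constant, and by \eqref{eq:rot} it is at least $1/m_i$. Thus
\[
g(\mu(v_k))-g(\mu(v_0))\geq\sum_{i=1}^k\omega(\Sigma_i).
\]
On the other hand, if $S\subset\{v_0,\dots,v_k\}$ has first point $v_p$ and last point $v_q$, then
\[
g_S(\mu(v_k))-g_S(\mu(v_0))
=\sum_{p<i\leq q}\big(c(v_i)-c(v_{i-1})\big)
+\sum_{i\leq p\text{ or }i>q}\eps m_i\,\omega(\Sigma_i)
<\sum_{i=1}^k\omega(\Sigma_i).
\]
Averaging over $S$ gives a contradiction.

Hence $\Lambda=\{v_0\}$, and for large $R$ the trajectory stays in $U_{v_0}$. Then $x(t)=r_{\eps t}(x(0))$, which cannot close up by time one. This final contradiction shows that $H$ is slow with critical set $V$.
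\end{proof}

\section{Invariant arcs and merging of fixed points}\label{sec:merge}

In this section $(M,\omega)$ is any closed connected symplectic manifold with $n\geq2$. A contractible one-periodic orbit with a capping disk has an action $\mathcal A$ and, if it is nondegenerate, a Conley--Zehnder index $\ind$. We normalize them so that a critical point of a slow Morse function, with the constant capping, has its value as action and its Morse index as index. Changing the capping changes $(\mathcal A,\ind/2)$ by an element of $\Gamma$, and every element occurs.

\begin{proposition}\label{prop:merge}
Let $\varphi=\varphi_H^1$ be nondegenerate with contractible one-periodic orbits. Suppose that its fixed points can be capped and divided into $r$ groups so that, within each group, the actions are equal and the indices lie in an interval $[2j+1,2j+2n-1]$ with $j\in\Z$. Then $\Arn(M,\omega)\leq r$.
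\end{proposition}

We begin with a model for a group $x_1,\dots,x_k$. On $\R^2\times\R^{2n-2}$, with coordinates $(q,p,z)$, let
\[
F(q,p,z)=a(q)\,p+Q_q(z).
\]
Here $a$ has simple zeros at $1,\dots,k$ and no others. The $Q_q$ are quadratic forms, and $Q_l$ is nondegenerate of index $\ind(x_l)-2j-1$ for $l=1,\dots,k$. We take $a$ affine and $Q_q$ constant near each $l$ and on each outer ray. The critical points of $F$ are $e_l=(l,0,0)$, of index $\ind(x_l)-2j$. Let $I$ be the segment $[0,k+1]$ of the $q$-axis, and let $B=I\times\{|p|,|z|\leq1\}$.

\begin{lemma}[cf.\ \cite{Takens}]\label{lem:collapse}
There is a smooth function $\widetilde F$ with at most one critical point that equals $F$ outside a compact subset of the interior of $B$.
\end{lemma}

\begin{proof}
Let $I_0$ be the segment $[1,k]$. Choose a diffeomorphism $\Theta:\R^{2n}\setminus\{e_1\}\to\R^{2n}\setminus I_0$ that is the identity outside a compact subset of the interior of $B$. The field $Y=2p\,\partial_p+z\,\partial_z$ satisfies $YF=2F$.

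For $i\geq1$ choose smooth $\chi_i\geq0$ with $Y\chi_i\geq0$, equal to zero near $I_0$ and to one outside the $2^{-i}$-neighborhood of $I_0$. Each $(\chi_iF)\circ\Theta$ extends smoothly by zero. Choose $\lambda_i>0$ with sum one, decreasing so fast that $\widetilde F=\sum\lambda_i(\chi_iF)\circ\Theta$ is smooth.

The function $\lambda=\sum\lambda_i\chi_i$ is smooth and positive off $I_0$. There $Y(\lambda F)=(Y\lambda+2\lambda)F$ is nonzero where $F\neq0$, and $\dd(\lambda F)=\lambda\,\dd F$ is nonzero where $F=0$. So only $e_1$ can be critical for $\widetilde F$.
\end{proof}

Now fix a new $\eps>0$ so small that the following hold for $0<t\leq2\eps$. The fixed points of $\varphi_F^t$ and $\varphi_{\widetilde F}^t$ are critical points \cite{Yorke}, those of $\varphi_F^t$ are nondegenerate, and $\varphi_F^{-t}\varphi_{\widetilde F}^t$ is supported in $B$. Put $\varphi_*=\varphi_F^\eps$.

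\begin{lemma}\label{lem:arc}
We can change $\varphi$ within $\Ham(M,\omega)$, keeping its fixed set, so that each group has a symplectic embedding $\iota$ of a neighborhood of $I\cup\varphi_*(I)$ with $\iota(e_l)=x_l$ and $\varphi\iota=\iota\varphi_*$ near $I$. The images for different groups are disjoint.
\end{lemma}

\begin{proof}
\emph{Step 1: the germs at the fixed points} (see also \cite[Lemma 2.3]{JY}). The germs of $\varphi$ at $x_l$ and of $\varphi_*$ at $e_l$ have indices of equal parity, hence the same sign of $\det(\mathrm{id}-\dd\varphi)$. The symplectic matrices with a given sign form a connected set. After rescaling to the linear parts, we can thus join the two germs, in a Darboux chart, by symplectic germs $f_t$ fixing $0$ with $|f_t(y)-y|\geq\delta|y|$ for some $\delta>0$.

The Hamiltonians generating this path are $O(|y|^2)$. If they are cut off at any small radius, their vector fields remain bounded by $C|y|$, with $C$ independent of the radius. So the cut-off flow creates no fixed point during a time interval of a fixed length. Finitely many such steps, with decreasing radii, make $\varphi$ equal to the model near $x_l$. Actions and indices do not change.

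The maps $(q-l,p,z)\mapsto(b(q-l),p/b,z)$ commute with the linear model at $e_l$. Using them, we fit the outer segments $[0,1]$ and $[k,k+1]$ and their $\varphi_*$-images into the charts at $x_1$ and $x_k$.

It remains to treat the open segments $(l,l+1)$, one at a time. Let $K\subset M$ be the union of the fixed points, the segments already treated, and their images under $\varphi$. From now on we only compose $\varphi$ on the left with flows of Hamiltonians supported away from $K$. This preserves the actions, the indices and the conjugacies already obtained.

\emph{Step 2: general position.} No point near $K$ has minimal period two. After a small perturbation, $\varphi^2$ therefore has finitely many fixed points. Extend $\iota$ along $(l,l+1)$, first as an embedded arc and then by the isotropic neighborhood theorem. Parametrize this arc by $\gamma:\R\to M$ so that the model map sends $\gamma(s)$ to $\gamma(s+1)$. We choose the arc generically away from its two ends. Then $\gamma$ and $\varphi\gamma$ miss $K$, and
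\begin{equation}\label{eq:generic}
\varphi^m\gamma(s)=\gamma(s')\ \Longrightarrow\ s'=s+m\qquad(m=0,1,2).
\end{equation}

We must move $\gamma_0(s)=\varphi\gamma(s)$ to $\gamma_1(s)=\gamma(s+1)$. These arcs agree for large $|s|$. The track of $\gamma$ under the Hamiltonian isotopy, together with the cappings of $x_l$ and $x_{l+1}$, determines a class of homotopies from $\gamma_0$ to $\gamma_1$ with fixed ends. By Stokes' theorem its area is, up to sign, the difference of the two actions, which is zero. Represent it by $D:\R\times[0,1]\to M$, with $D(s,t)$ independent of $t$ for $|s|\geq L$. Put $O=(-L,L)\times(0,1)$.

Write $y\to y'$ if $\varphi D(y)=D(y')$. We claim that $D$ can be chosen so that
\begin{equation}\label{eq:order}
(s,t)\to(s',t')\ \Longrightarrow\ s'>s .
\end{equation}
If both points lie outside $O$, then $s'=s+1$ by \eqref{eq:generic}. Take $D$ generic on $O$. Since $2n\geq4$, the set $D(O)$ misses $K$, the fixed points of $\varphi^2$, and the curves $\varphi^m\gamma$ with $-1\leq m\leq2$. So no point of $O$ is related to a point outside $O$. If $n\geq3$, there are no related pairs in $O\times O$ either.

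If $n=2$, the related pairs in $O\times O$ are isolated, and the points occurring in them form a closed discrete subset of $O$. There is no triple $y\to y'\to y''$ in $O$: its points would be distinct, with six parameters satisfying eight equations. The pairs violating \eqref{eq:order} form a compact set, so they are finite in number. Reparametrize $D$ by a compactly supported diffeomorphism of $O$ that moves their first entries leftward into $\{s<0\}$, moves their second entries rightward into $\{s>0\}$, and fixes the rest of the discrete set. This proves the claim.

\emph{Step 3: moving the arc.} For $|u|\leq L+1$, let $U_u$ be the closed $\eta$-neighborhood of $D([u-3\eta,u+3\eta]\times[0,1])$. By \eqref{eq:order} and compactness, for small $\eta>0$ we have
\begin{equation}\label{eq:causal}
\varphi(U_u)\cap U_{u'}=\emptyset\qquad\text{whenever }u'\leq u .
\end{equation}
Let $\Psi$ be the endpoint of any isotopy from the identity whose Hamiltonian at time $u$ is supported in $U_u$. Then $\Fix(\Psi\varphi)=\Fix(\varphi)$. Indeed, no old fixed point lies in any $U_u$. If the isotopy carried $\varphi(x)\neq x$ to $x$, it would start moving this point at some time $u'$ and stop at some time $u\geq u'$. Then $\varphi(x)\in U_{u'}$ and $x\in U_u$, contrary to \eqref{eq:causal}.

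We therefore sweep from left to right. Let $\gamma^u(s)=D(s,h(u-s))$, where $h$ rises from $0$ to $1$ on $[-\eta,\eta]$. After a small generic perturbation on $\{|s-u|<\eta,\ |s|<L\}$, these arcs are embedded and miss $K$. Here we use \eqref{eq:generic} and $2n\geq4$. The area $A(u)$ swept up to time $u$ has compact support in $(-L-1,L+1)$, since the total area is zero.

We cancel $A(u)$ by the usual spiral, as in \cite[Lemma 2.7]{JY}. Choose $b$ supported in $(-3\eta,-2\eta)$ with $\int b^2=2$, and a cutoff $A_1$ in $(-L-1,L+1)$ equal to one on the support of $A$. In the chart $\iota$, displace $\gamma^u(s)$ within one symplectic plane of the $z$-factor by
\[
m^{-1/2}\,b(s-u)\big(\pm A(u)\cos ms,\ A_1(u)\sin ms\big).
\]
This adds exactly the area $\pm A(u)$, and we choose the sign that cancels. For large $m$ the arcs stay embedded, and their moving parts lie in the interior of $U_u$.

Now $\int\omega(\partial_u\gamma^u,\partial_s\gamma^u)\,\dd s=0$ for all $u$. So the covector field $\omega(\partial_u\gamma^u,\cdot)$ along $\gamma^u$ is the differential of a function supported in $U_u\setminus K$ and depending smoothly on $u$. These functions generate a map $\Psi$ as above with $\Psi\gamma_0=\gamma_1$. Replace $\varphi$ by $\Psi\varphi$.

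\emph{Step 4: the germ along the arc.} The germ $f=\iota^{-1}\varphi\iota\varphi_*^{-1}$ fixes $[l,l+1]$ pointwise and is the identity near both ends. We claim that the loop $\dd f$ in $Sp(2n)$ is contractible. By our choice of the class of $D$, the new track of $\gamma$ together with the two cappings can be deformed into the arc. So the trivialization $\dd\iota$ extends over them, and the Hamiltonian isotopy lifts $\dd\varphi$ along the arc to a path in the universal cover of $Sp(2n)$. At both ends, the index exceeds that of the model by $2j$. Hence the lift differs from that of $\dd\varphi_*$ by the same deck transformation at both ends. This proves the claim.

Let $S_\delta(q,p,z)=(q,\delta^2p,\delta z)$. Along the axis $\dd f$ fixes $\partial_q$, and therefore preserves $\dd p$. It follows that the symplectic germs $S_\delta^{-1}fS_\delta$ extend smoothly to $\delta=0$, with limit
\[
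(q,p,z)\longmapsto\big(q,\ p+Q'_q(z),\ T(q)z\big).
\]
Here $T$ is a loop in $Sp(2n-2)$. Every such loop determines unique quadratic forms $Q'_q$ that make this map symplectic. Since $\pi_1Sp(2n-2)\cong\pi_1Sp(2n)$, the loop $T$ is contractible. So $f$ is isotopic to the identity through symplectic germs that fix the segment pointwise and are the identity near its ends.

The generating Hamiltonians can be taken to vanish, with their first derivatives, on the segment. Cutting them off at a small distance $\delta$ gives a Hamiltonian diffeomorphism with germ $f$ that moves points by $O(\delta)$. It is supported near a compact arc without fixed points of $\varphi$. Composing $\varphi$ with its inverse gives the conjugacy along $[l,l+1]$ and creates no fixed point.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:merge}]
The map $S_\delta$ multiplies both the symplectic form and $F$ by $\delta^2$, so it commutes with the flow of $F$. The Hamiltonian diffeomorphism
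\[
\Xi_\delta=S_\delta\,\varphi_F^{-\eps}\varphi_{\widetilde F}^{\eps}\,S_\delta^{-1}
\]
is supported in $S_\delta(B)$. For small $\delta$ this set lies in the neighborhood of $I$ given by Lemma~\ref{lem:arc}. Replace $\varphi$ by $\varphi\circ\iota\Xi_\delta\iota^{-1}$. On $\iota S_\delta(B)$, which contains the whole group, the new map is conjugate to $\varphi_{\widetilde F}^\eps$ and has at most one fixed point. Elsewhere it is unchanged. Doing this for every group leaves at most $r$ fixed points.
\end{proof}

\section{Spectral invariants and the lower bound}\label{sec:lower}

From now until Section~\ref{sec:four}, $M$ is an orbit with $n\geq2$.

\begin{proposition}\label{prop:lower}
If $\Gamma_0$ is discrete, then $\Arn(M,\omega)\geq\kappa(M,\omega)$.
\end{proposition}

We use real coefficients and the Novikov ring of $\Gamma$, with $\deg q^A=2c_1(A)$. For the invariant complex structure, all nonconstant holomorphic spheres are regular and have $c_1\geq2$. The constructions of Floer theory in \cite{HS,PSS} thus apply with this complex structure for every invariant K\"ahler form.

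Let $\sigma_v\in H^{2\ell(v)}(M)$, $v\in V$, be the Schubert classes. Their quantum structure constants are nonnegative. Fulton and Woodward \cite[Theorem 9.1]{FW} identify the minimal powers of $q$ in a product of Schubert classes with the minimal degrees of chains of edges. In particular, no such product is zero. Applied to $\sigma_v$ and the class dual to $\sigma_w$, their theorem also gives:
\begin{itemize}
\item[(Q)] If an edge $e$ joins $v$ and $w$, then $q^A\sigma_w$ occurs in $\sigma_u*\sigma_v$ for some $u$ with $\ell(u)>0$ and some $A$ with $\omega(A)\leq\omega(e)$. If $\ell(v)<\ell(w)$, one can take $A=0$.
\end{itemize}

Let $\varphi=\varphi_H^1$ have finitely many fixed points.

\begin{lemma}\label{lem:local}
The local Floer homology of a capped fixed point of $\varphi$ is supported in the degrees $[2j+1,2j+2n-1]$ for some $j\in\Z$.
\end{lemma}

\begin{proof}
Let $2d$ be the algebraic multiplicity of the eigenvalue one. By \cite[Sections 3 and 4]{GG10}, the local Floer homology is a shift of the local Morse homology of an isolated critical point of a function on $\R^{2d}$, and the shift is even if $d=n$. At a local extremum this homology occupies a single degree. Otherwise it is supported in $[1,2d-1]$. This settles the case $d=n$. If $d<n$, the support lies in $2n-3$ consecutive degrees, and these always fit into an interval of the stated form.
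\end{proof}

For a nonzero homogeneous quantum cohomology class $a$, let $\rho(a)$ be the negative of the spectral invariant of $H$ for the Poincar\'e dual of $a$ \cite{Oh}. We need three standard properties.
\begin{itemize}
\item[(S1)] $\rho(q^Aa)=\rho(a)+\omega(A)$. If $q^A\sigma_v$ occurs in $a$, then $\rho(a)\leq\omega(A)+\max|H|$.
\item[(S2)] Some capped fixed point has action $-\rho(a)$ and nonzero local Floer homology in degree $2n-\deg a$.
\item[(S3)] If $\ell(u)>0$ and $\sigma_u*a\neq0$, then $\rho(\sigma_u*a)>\rho(a)$.
\end{itemize}
The last two are usually stated for rational forms; see \cite{GG09}. We recall why discreteness of $\Gamma_0$ is enough.

It implies that the capped orbits with mean index in a bounded interval have a discrete set of actions. In a fixed degree, the Floer homology of a short action interval around $-\rho(a)$ is then the sum of the local Floer homologies at that action. It is nonzero by the definition of $\rho$. This gives (S2).

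For (S3), take $f\leq0$ whose zero set is a union of small disjoint closed balls around the fixed points. For small $t>0$, composing with $\varphi_{tf}^1$ changes neither the fixed points nor their actions. By (S2) and continuity it does not change $\rho$. The class dual to $\sigma_u$ is represented by a cycle that avoids the balls, so its spectral invariant for $tf$ is negative. The triangle inequality now gives (S3).

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
By (S2) and Lemma~\ref{lem:local}, all the pairs $(\rho(a),\tfrac12\deg a)$ lie in a union of $\#\Fix(\varphi)$ windows. In particular, in each degree the values of $\rho$ lie in finitely many cosets of $\Gamma_0$.

Let $\mathcal P_v$ be the set of classes of degree $2\ell(v)$ in which all the $q^A\sigma_u$ have nonnegative coefficients and $q^0\sigma_v$ has a positive coefficient. By (S1) and discreteness, we may define
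\[
c(v)=\max\{\rho(a):a\in\mathcal P_v\}.
\]
The points $(c(v),\ell(v))$ lie in the same windows, so it suffices to show that $c$ is admissible.

Let an edge $e$ join $v$ and $w$, take $u$ and $A$ from (Q), and let $a\in\mathcal P_v$ attain the maximum. There is no cancellation in $\sigma_u*a$, so $q^{-A}\sigma_u*a\in\mathcal P_w$. By (S1) and (S3),
\[
c(w)\geq\rho(\sigma_u*a)-\omega(A)>c(v)-\omega(A).
\]
If $\ell(v)<\ell(w)$, this gives $c(w)>c(v)$. Exchanging $v$ and $w$ gives $c(v)>c(w)-\omega(e)$. These are the inequalities \eqref{eq:adm}.
\end{proof}

\section{The number of fixed points on an orbit}

We first record a supply of admissible functions.

\begin{lemma}\label{lem:length}
If an edge $e$ joins $v$ and $w$, then $\ell(w)-\ell(v)<c_1(e)$.
\end{lemma}

\begin{proof}
The normal bundle of $e$ is globally generated, so it splits equivariantly into line bundles of degrees $k_i\geq0$. A summand of degree zero has the same weight at $v$ and at $w$. Hence $\ell(w)-\ell(v)\leq1+\sum k_i=c_1(e)-1$.
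\end{proof}

Let $A_1,\dots,A_b$ be the classes of the Schubert curves, where $b=b_2(M)$. Every edge is a nonnegative combination of them. Each $A_i$ is a line in the fiber of a homogeneous fibration whose base has complex dimension at least $b-1$ and whose fiber has $b_2=1$. The Kobayashi--Ochiai bound \cite{KO} for the fiber gives
\begin{equation}\label{eq:KO}
c_1(A_i)\leq n-b+2,\qquad\text{and}\quad c_1(A_i)\leq n\ \text{ unless }M=\CP^n .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $c$ be admissible. The stable and unstable manifolds of the gradient flow of our circle action are opposite Bruhat cells, so the flow is Morse--Smale.

Let $\Sigma$ be a gradient sphere from $v$ to $w$. Then $v<w$ in the Bruhat order, so some edge path from $v$ to $w$ has increasing $\ell$. This gives $c(v)<c(w)$. Under the complexified torus, $\Sigma$ degenerates to a connected union of edges through $v$ and $w$ with total area at most $\omega(\Sigma)$. This gives $c(w)-c(v)<\omega(\Sigma)$.

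Proposition~\ref{prop:realize} now provides a nondegenerate Hamiltonian diffeomorphism whose fixed points have $(\mathcal A,\ind/2)=(c(v),\ell(v))$. Points in one window can be recapped to have equal actions and indices in $[2j+2,2j+2n-2]$. By Proposition~\ref{prop:merge}, $\Arn\leq\kappa$.

If $\Gamma_0$ is discrete, Proposition~\ref{prop:lower} gives equality. Otherwise $\Gamma_0$ is dense, so $b\geq3$, and $N\leq n-1$ by \eqref{eq:KO}. For small $\delta>0$ and $0\leq l\leq n$ we can then choose sphere classes $B_l$ with
\[
1\leq l-c_1(B_l)\leq n-1,\qquad|\omega(B_l)-\delta l|<\delta/3 .
\]
The function $c(v)=\omega(B_{\ell(v)})$ is admissible and needs only one window. So $\kappa=1$, while $\Arn\geq1$ by the Lefschetz theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
The case $M=S^2$ is classical, so let $n\geq2$ and rescale so that $[\omega]=c_1$. By Lemma~\ref{lem:length}, $c=\ell$ is admissible. The points $(l,l)$ fall into $N$ classes modulo $\Gamma=\Z\cdot(N,N)$. Hence $\Arn\leq N$.

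For completeness we recall the known lower bound. Suppose that $\varphi$ has $m$ fixed points, and let $\ell(u)=1$. The quantum powers $\sigma_u^k$ are nonzero by positivity. The numbers $\rho(\sigma_u^k)$ increase strictly, lie in $m$ cosets of $N\Z$, and are at most $k+\max|H|$. Every $m$ steps they grow by at least $N$, so $m\geq N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Again we may assume $n\geq2$. Choose $i$ minimizing $t=\omega(A_i)/c_1(A_i)$. Then $t\,c_1(e)\leq\omega(e)$ for every edge, so $c=t\ell$ is admissible. The points $(tl,l)$ fall into at most $c_1(A_i)$ classes modulo $\Gamma$. Hence $\Arn\leq c_1(A_i)$. On $G/T$ all the $c_1(A_i)$ equal two. In general, \eqref{eq:KO} gives $\Arn\leq n<\crit(M)$ unless $M=\CP^n$, where the conjecture holds by \cite{Fortune}.
\end{proof}

\begin{remark}
The answer can depend on the arithmetic of the areas. Consider $(S^2)^3$ with areas $a_1\leq a_2\leq a_3$, so that $\Gamma_0$ is generated by $a_2-a_1$ and $a_3-a_1$. Its Arnold number is one if $\Gamma_0$ meets $(0,a_1)$, and two otherwise.

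Indeed, if one window suffices, the increment $\delta\in(0,a_1)$ of $c$ along an edge of area $a_1$ satisfies $\delta\in\Gamma_0$ or $a_1-\delta\in\Gamma_0$. Conversely, given $\lambda\in\Gamma_0\cap(0,a_1)$, choose $r\in(0,\lambda]$ congruent to $a_1$ modulo $\lambda$. Then let $c$ take the values $-r,0,\lambda,\lambda+r$ for $\ell=0,1,2,3$. For example, the areas $(2,3,3)$ give one and the areas $(1,2,2)$ give two.
\end{remark}

\section{A construction with one fixed point in dimension four}\label{sec:four}

In this last section $n=2$. Every Hamiltonian diffeomorphism has a fixed point \cite{FO,LT}. By Proposition~\ref{prop:merge}, it therefore suffices to find a slow Morse function whose critical points can be recapped to have equal actions and indices in $[1,3]$.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $M$ be the blow-up of $\CP^2$ at $k$ general points, $1\leq k\leq6$, with $[\omega]=c_1$. An exceptional sphere shows that $(1,1)\in\Gamma$. Blowing up two more general points still gives a del Pezzo surface, and its K\"ahler cone is open. By \cite{MP}, $M$ thus contains two disjoint symplectic balls $\{\pi|z|^2\leq1+\delta\}$ for some small $\delta>0$.

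Choose a Morse function $f$ on $M$ with one minimum, one maximum, and all other critical points of index two and value zero. By the disk theorem, we can arrange that the two balls are the sets $\{\pm f\geq2-\delta\}$, and that $f=\pm(3-\pi|z|^2)$ on them.

Let $g$ be a smooth odd function with $0<g'<1$ and $g(3)=1$ whose derivative on $[-2+\delta,2-\delta]$ is a very small constant. Then $g\circ f$ is slow. On the balls its flow rotates with frequency less than one, and on their complement it is a small multiple of $f$. Its critical points have $(\mathcal A,\ind/2)$ equal to $(-1,0)$, $(0,1)$ or $(1,2)$. All of these are congruent to $(0,1)$ modulo $\Gamma$.

Now suppose that $N=1$ and $\Gamma_0$ is dense. Let $H$ be a $C^2$-small Morse function. For each critical point $v$ there is a sphere class $A_v$ with $\ind(v)-2c_1(A_v)\in\{1,2\}$ and with $\omega(A_v)$ as close to $H(v)$ as we like. Add small bump functions, constant near the critical points, to obtain $H(v)=\omega(A_v)$. The function remains slow with the same critical points. After recapping, all actions are zero and all indices are one or two.
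\end{proof}

\phantomsection
\end{document}
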